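\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\newenvironment{xmps}[1][Examples.]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1}]}{\end{trivlist}}

\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Forms of low degree over fields of finite degree of imperfection\footnotetext{\textit{Mathematics Subject Classification (MSC2020):} 11E76; 14G17; 14F42}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

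\maketitle

\begin{abstract}
Let $K$ be a field of characteristic $p>0$ with $[K:K^p]=p^r$. We prove that forms of degrees $d_1,\ldots,d_m$ in more than $\sum d_i^{2r+1}$ variables over $K$ have a nontrivial common zero in an extension of degree prime to $p$. It follows that, at the characteristic, a field has finite diophantine dimension exactly when it has finite dimension in the sense of Kato and Kuzumaki. This is the qualitative form of their conjecture, which is known to fail in characteristic zero. The main step shows that Frobenius divides by $p^s$ the dimension of a variety needed to carry a nonzero genus of chromatic height $s$. It does not use resolution of singularities. We also treat norm groups in Milnor $K$-theory and Chow groups of zero-cycles.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $K$ be a field. Following Lang (\cite{Lan52}), one says that $K$ is $C_i$ if every form of degree $d$ in more than $d^i$ variables over $K$ has a nontrivial zero. In order to compare this condition with cohomological dimension, Kazuya Kato and Takako Kuzumaki (\cite{KK86}) replaced rational points by norms from closed points in Milnor $K$-theory. This led them to properties $C_i^q$, of which $C_i^0$ asks for a zero-cycle of degree one. They conjectured that
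\[
K \text{ is } C_i^q \quad\Longleftrightarrow\quad \dim K\leq i+q.
\]
The conjecture can be studied one prime at a time (definition \ref{KKdef}). At a prime invertible in $K$, the dimension is the usual cohomological one. At the characteristic $p$, it is defined through differential forms and equals $r$ or $r+1$, where $[K:K^p]=p^r$. We call $r$ the \emph{degree of imperfection} of $K$.

For arbitrary fields, even the qualitative content of the conjecture is false. Merkurjev (\cite{Mer91}) constructed fields of characteristic zero and cohomological dimension $2$ with anisotropic quadratic forms in arbitrarily many variables. By Springer's theorem, these forms stay anisotropic in odd degree extensions, so the dimension gives no bound on $i$. Colliot-Th\'el\`ene and Madore (\cite{CM04}) found counterexamples to the conjecture in dimension $1$. The positive results concern fields of arithmetic or geometric origin, such as local fields, number fields, function fields and iterated Laurent series fields: see \cite{Wit15}, \cite{Izq18} and the recent \cite{GK26}.

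We show here that, at the characteristic, there is a bound valid for \emph{all} fields.

\medskip
\noindent\textbf{Theorem} (see theorem \ref{main}).
\textit{Let $K$ be a field of characteristic $p>0$ with $[K:K^p]\leq p^r$, and let $f_1,\ldots,f_m$ be forms over $K$ of degrees $d_1,\ldots,d_m$ in $N$ variables. If
\[
N>d_1^{2r+1}+\cdots+d_m^{2r+1},
\]
then they have a nontrivial common zero in a finite extension of $K$ of degree prime to $p$.}
\medskip

Thus $K$ is $C_i^0$ at $p$ for some $i$ if and only if its dimension at $p$ is finite (corollary \ref{equiv}). If the absolute Galois group of $K$ is a pro-$p$ group, then $K$ is $C_{2r+1}$ in the sense of Lang. More generally, $K$ is $C^q_{2(r-q)+1}$ at $p$ for $0\leq q\leq r$ (theorem \ref{KKq}). We do not reach the exponent predicted by Kato and Kuzumaki: the best exponent valid for all fields of degree of imperfection $r$ lies between $r+1$ and $2r+1$, and we do not determine it for $r>0$.

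To our knowledge, no bound polynomial in the degree was available in this generality for any $r>0$. Brauer's diagonalization method (\cite{Bra45}) gives bounds that grow faster than any power of the degree. The case $r=0$ follows from an observation of Markus Rost (\cite{Ros08}, see also remark 9.2 in \cite{Hau12}), obtained by letting Frobenius act on coherent sheaves: over a perfect field of characteristic $p$, a projective variety whose Euler characteristic is prime to $p$ has a closed point of degree prime to $p$. Tsen's argument then covers function fields over perfect fields, but it needs finite transcendence degree.

Over an imperfect field, Rost's observation produces a point after a purely inseparable extension. Our second result, on which the first one rests, bounds this extension.

\medskip
\noindent\textbf{Theorem} (see theorem \ref{insep}).
\textit{Let $K$ be any field of characteristic $p>0$, $s$ a positive integer and $Q$ a power of $p$ with $Q\geq d\,m^{1/s}$. Then $m$ forms of degree $d$ in more than $md^s$ variables over $K$ have a nontrivial common zero in a finite extension of $K^{1/Q}$ of degree prime to $p$.}
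\medskip

To pass from this statement to the previous one, we turn the elements of a $p$-basis of $K$ into coordinates. A form over $K$ becomes a form over $K^Q[T_1,\ldots,T_r]$ of degree less than $Q$ in each $T_k$. Looking for polynomial solutions gives a system over $K^Q$ whose number of equations is proportional to $Q^r$. We can afford to extract $Q$th roots, because this only brings us back to $K$. For $s=r+1$ and large $Q$, these roots are enough.

The article is organized as follows.

Section \ref{morava} builds, in characteristic $p$, a substitute for connective Morava $K$-theory of height $s$ at the same prime $p$ (proposition \ref{exact}). We import it from characteristic zero with the nearby cycles functor. This way of using nearby cycles comes from the work of Frankland and Spitzweck (\cite{FS17}) and of Primozic (\cite{Pri20}) on Steenrod operations; see also \cite{AE25}.

Section \ref{essential} introduces $j$-essential schemes, which play the role of varieties of dimension $j(p^s-1)$ with nonzero Morava genus. They satisfy degree formulas in the style of Rost and of Levine and Morel (\cite{LM07}), and systems of forms provide examples (proposition \ref{forms}).

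Section \ref{frobenius} contains the main geometric argument. By dividing repeatedly by purely inseparable maps of degree $p$, we prove that the Frobenius twist of a $j$-essential scheme is $j'$-essential for some $j'\leq j/p^s$ (corollary \ref{contract}). Theorem \ref{insep} follows.

Section \ref{descent} proves theorem \ref{main}.

Section \ref{appl} draws the consequences for the properties $C_i^q$ and for zero-cycles.

\subsection*{Notations}

We fix a prime $p$. A \emph{form} is a homogeneous polynomial of positive degree (the zero polynomial is allowed). A \emph{$p'$-extension} is a finite field extension of degree prime to $p$. The \emph{$p$-part} of a positive integer is the largest power of $p$ that divides it. If $Q$ is a power of $p$, then $K^Q$ is the subfield of $Q$th powers of $K$. A \emph{variety} is an integral projective scheme over a field; it need not be geometrically reduced. The residue field of a point $z$ is $\kappa(z)$.

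\section{Truncated Morava homology} \label{morava}

All the motivic homotopy theory that we need is gathered in this section and in the proof of proposition \ref{forms}.

We fix a field $K$ of characteristic $p$ and an integer $s\geq1$, and we set $e:=p^s-1$.

We write $\SH(S)$ for the stable motivic homotopy category of a scheme $S$. If $E\in\SH(\mathbb F_p)$ and $f:X\to\Spec K$ is projective, the Borel--Moore homology of $X$ is
\[
E_{a,b}(X):=\mathrm{Hom}_{\SH(X)}(\Sigma^{a,b}\mathbf 1_X,f^!E_K).
\]
It is covariant in $X$ and takes exact triangles in $E$ to long exact sequences (\cite{CD19}, \cite{Deg18}). We denote by $\MGL$ the algebraic cobordism spectrum and by $H$ the spectrum of motivic cohomology with coefficients in $\mathbb F_p$. We shall use the following four results.

\begin{enumerate}
\item[(A)] \emph{Chow groups} (\cite{Voe02}, \cite{Blo94}, and section 4 of \cite{Hoy15} for base change from $\mathbb F_p$ to $K$). The group $H_{a,b}(X)$ is the higher Chow group $\CH_b(X,a-2b;\mathbb F_p)$. In particular, it vanishes for $a<2b$, and $H_{2b,b}(X)=\CH_b(X)/p$ compatibly with pushforward. Also, $H_{a,b}(\Spec K)=0$ for $b>0$.

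\item[(B)] \emph{Orientation} (\cite{Lev08}, \cite{Deg18}). The Lazard ring $\mathbb L$ acts on $\MGL$, compatibly with base change. If $X$ is closed in $\mathbb P^n_K$, then
\[
\MGL_{a,b}(X)\simeq\MGL_X^{2n-a,n-b}(\mathbb P^n_K),
\]
and pushing forward to $\mathbb P^n_K$ amounts to forgetting the support. If $x:=c_1(\mathcal O(1))$, then $x^{n+1}=0$ and $x^n$ is the class of a rational point. Moreover $c_1(\mathcal O(d))=[d](x)$, where $[d]$ is the $d$-series of the universal formal group law.

\item[(C)] \emph{The Hopkins--Morel isomorphism} (\cite{Hoy15}, theorem 7.12). Write $\mathbb L=\mathbb Z[a_1,a_2,\ldots]$, with generators $a_i$ of degree $i$ as in loc.~cit. Over a field of characteristic zero, the orientation of $H$ induces an equivalence $\MGL/(p,a_1,a_2,\ldots)\simeq H$.

\item[(D)] \emph{Purity} (\cite{Spi18}). Let $\sigma$ and $\eta$ be the inclusions of the closed and generic points of $\Spec\mathbb Z_p$. There is a commutative ring spectrum $H_{\mathbb Z_p}$ whose pullbacks along $\sigma$ and $\eta$ are $H$, and $\sigma^!H_{\mathbb Z_p}\simeq\Sigma^{-2,-1}H$ as an $H$-module.
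\end{enumerate}

We set $\Psi:=\sigma^*\eta_*:\SH(\mathbb Q_p)\to\SH(\mathbb F_p)$. By (D), localization gives a triangle of $H$-modules $\Sigma^{-2,-1}H\to H\to\Psi H$. Its first map is an element of $H^{2,1}(\mathbb F_p)=0$. We obtain the splitting used in \cite{FS17} and \cite{Pri20},
\begin{equation} \label{split}
\Psi H\simeq H\oplus\Sigma^{-1,-1}H,
\end{equation}
in which the unit of $\Psi H$ is the unit of the first summand.

Let $I\subset\mathbb L$ be the ideal generated by $p$ and the $a_i$ with $i\neq e$, so that $\mathbb L/I=\mathbb F_p[a_e]$. For $j\geq0$, we consider the $\MGL$-module
\[
M_j:=\MGL/\big(p,\ a_e^{j+1},\ a_i\ (i\neq e)\big)\in\SH(\mathbb Z_p),
\]
that is, the tensor product over $\MGL$ of the cofibers of the listed elements. We set $M_{-1}:=0$. The octahedral axiom, applied to $a_e^{j+1}=a_e\cdot a_e^j$, provides triangles
\[
\Sigma^{2e,e}M_{j-1}\overset v\longrightarrow M_j\longrightarrow M_0
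\]
in which $v$ is compatible with multiplication by $a_e$ on $\MGL$.

\begin{dfn}
We set $E_j:=\Psi\eta^*M_j\in\SH(\mathbb F_p)$. The \emph{$j$th truncated Morava group} of a projective $K$-scheme $X$ is
\[
A_j(X):=(E_j)_{2je,je}(X).
\]
The \emph{genus} is the pushforward map $\gamma:A_j(X)\to A_j(\Spec K)$.
\end{dfn}

By (C), we have $E_0\simeq\Psi H$. The composites $\MGL\to\sigma^*M_j\to\sigma^*\eta_*\eta^*M_j$ define maps $u_j:\MGL\to E_j$ in $\SH(\mathbb F_p)$. By construction,
\begin{equation} \label{relations}
u_j\circ a_e=v\circ\Sigma^{2e,e}u_{j-1},\qquad u_j\circ p=0\qquad\text{and}\qquad u_j\circ a_i=0\quad\text{for } i\neq e.
\end{equation}

\begin{prop} \label{exact}
For all $j\geq0$, there is an exact sequence
\[
A_{j-1}(X)\overset v\longrightarrow A_j(X)\overset c\longrightarrow\CH_{je}(X)/p\longrightarrow0,
\]
natural in the projective $K$-scheme $X$. In particular, $A_0(X)=\CH_0(X)/p$.
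\end{prop}

\begin{proof}
The splitting \eqref{split} gives
\[
(E_0)_{a,b}(X)=H_{a,b}(X)\oplus H_{a+1,b+1}(X).
\]
By (A), this group is zero for $a<2b$ and equal to $\CH_b(X)/p$ for $a=2b$. The triangles $\Sigma^{2e,e}E_{j-1}\to E_j\to E_0$ then show, by induction on $j$, that $(E_j)_{a,b}(X)=0$ for $a<2b$. Our sequence is part of the long exact sequence of the $j$th triangle. The next term there is $(E_{j-1})_{2b-1,b}(X)$ with $b=(j-1)e$, and it vanishes.
\end{proof}

\begin{lem} \label{nonzero}
For all $j\geq0$, the element $u_j(a_e^j)\in A_j(\Spec K)$ has order $p$.
\end{lem}

\begin{proof}
By \eqref{relations}, this element is $v^j(u_0(1))$, and $u_0(1)$ generates $A_0(\Spec K)=\mathbb F_p$. For $j\geq1$, the kernel of $v:A_{j-1}(\Spec K)\to A_j(\Spec K)$ is a quotient of
\[
(E_0)_{2je+1,je}(\Spec K)=H_{2je+1,je}(\Spec K)\oplus H_{2je+2,je+1}(\Spec K),
\]
which is zero by (A).
\end{proof}

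\begin{rmk}
The surjectivity of $c$ provides every variety of dimension $je$, however singular, with a class that lifts its fundamental cycle. The class is not unique. It will serve in place of a resolution of singularities.
\end{rmk}

\section{Essential schemes} \label{essential}

We now study the schemes on which the genus does not vanish. We keep $K$, $s$ and $e=p^s-1$ as above.

\begin{dfn}
A projective $K$-scheme $X$ is \emph{$j$-essential} if $\gamma:A_j(X)\to A_j(\Spec K)$ is not the zero map.
\end{dfn}

\begin{rmks} \label{basic}
\begin{enumerate}
\item If $X$ is $j$-essential and $X\to W$ is a morphism of projective $K$-schemes, then $W$ is $j$-essential.
\item On $A_0$, the genus is the degree modulo $p$. Hence $X$ is $0$-essential if and only if it has a point in a $p'$-extension of $K$.
\item If some $\xi\in A_j(X)$ satisfies $\gamma(\xi)\neq0$ and $c(\xi)=0$, then $j\geq1$ and $X$ is $(j-1)$-essential. Indeed, $\xi=v(\xi')$ by proposition \ref{exact}, and $\gamma(\xi)=v(\gamma(\xi'))$.
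\end{enumerate}
\end{rmks}

\begin{lem} \label{devissage}
If $X$ is $j$-essential but not $(j-1)$-essential, then $X$ contains a $j$-essential subvariety of dimension $je$.
\end{lem}

\begin{proof}
Choose $\xi\in A_j(X)$ with $\gamma(\xi)\neq0$, and write $c(\xi)=\sum n_k[Z_k]$ with subvarieties $Z_k$ of dimension $je$. Lift $n_k[Z_k]$ to $\xi_k\in A_j(Z_k)$. The difference between $\xi$ and the sum of the images of the $\xi_k$ is killed by $c$. By remark \ref{basic}.3, its genus is zero. Thus $\gamma(\xi_k)\neq0$ for some $k$.
\end{proof}

\begin{lem}[Degree formulas] \label{degree}
Let $g:Z'\to Z$ be a surjective morphism of varieties of dimension $je$.
\begin{enumerate}
\item If $g$ is birational and $Z$ is $j$-essential but not $(j-1)$-essential, then $Z'$ is $j$-essential.
\item If $g$ has degree $p$ and $Z'$ is $j$-essential, then $Z$ is $(j-1)$-essential.
\end{enumerate}
\end{lem}

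\begin{proof}
For the first assertion, choose $\xi\in A_j(Z)$ with $\gamma(\xi)\neq0$. We have $c(\xi)=a[Z]$ for some $a\in\mathbb F_p$, and we lift $a[Z']$ to $\xi'\in A_j(Z')$. Then $c(\xi-g_*\xi')=0$, so $\gamma(\xi')=\gamma(\xi)$ by remark \ref{basic}.3.

For the second one, choose $\xi'\in A_j(Z')$ with $\gamma(\xi')\neq0$. Since $c(\xi')$ is a multiple of $[Z']$ and $g_*[Z']=p[Z]$, we have $c(g_*\xi')=0$. The same remark applies to $g_*\xi'$.
\end{proof}

The next statement requires neither smoothness nor the expected dimension.

\begin{prop} \label{forms}
Let $X\subset\mathbb P^n_K$ be defined by forms $f_1,\ldots,f_m$ of degrees $d_1,\ldots,d_m$, and let $\delta_i$ be the $p$-part of $d_i$. If $n\geq\sum\delta_i^s$, then $X$ is $j$-essential for
\[
j=\sum_{i=1}^m\frac{\delta_i^s-1}{p^s-1}.
\]
\end{prop}

\begin{proof}
After restricting to a linear subspace, we may assume that $n=\sum\delta_i^s$. Then $n-m=je$.

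The class $c_1(\mathcal O(d_i))$ vanishes on the open set $f_i\neq0$, so it lifts to a class with support in the zero locus of $f_i$. The product of these lifts is an element
\[
\varepsilon\in\MGL^{2m,m}_X(\mathbb P^n_K)\simeq\MGL_{2je,je}(X),
\]
whose image in $\MGL^{2m,m}(\mathbb P^n_K)$ is $\prod_i[d_i](x)$.

Let us compute this product modulo $I$. The coefficient of $x^{k+1}$ in $[p](x)$ has degree $k$ in $\mathbb L$ and equals $p$ for $k=0$. It therefore lies in $I$ for $k<e$. For $k=e$, by Lazard's description of $\mathbb L$, it equals $\pm(p^e-1)a_e$ modulo decomposable elements. So, modulo $I$, the series $[p](x)$ starts with $\pm a_ex^{p^s}$. If $d$ is prime to $p$, then $[d](x)$ starts with $dx$. By composition, we get
\[
[d_i](x)\equiv\lambda_i\,a_e^{(\delta_i^s-1)/e}\,x^{\delta_i^s}\mod\big(I,x^{\delta_i^s+1}\big)
\]
for some integer $\lambda_i$ prime to $p$. As $x^{n+1}=0$, it follows that
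\[
\prod_i[d_i](x)=\lambda a_e^jx^n+\sum_{k=0}^nb_kx^k
\]
with $\lambda$ prime to $p$ and all $b_k\in I$.

Pushforward to $\Spec K$ is $\mathbb L$-linear and sends $x^n$ to $1$. By \eqref{relations}, $u_j$ kills $I\cdot\MGL_{*,*}(\Spec K)$. Hence $\gamma(u_j(\varepsilon))=\lambda\,u_j(a_e^j)$, which is nonzero by lemma \ref{nonzero}.
\end{proof}

\section{Contraction by Frobenius} \label{frobenius}

According to lemma \ref{degree}, a quotient of degree $p$ lowers $j$ by one. We shall see that many such quotients can be performed above a single Frobenius twist. The following invariant counts how many have been used.

\begin{dfn}
Let $g:X\to W$ be a morphism of projective $K$-schemes. The \emph{rank} of $g$ at a point $z\in X$ is the dimension of the $\kappa(z)$-subspace of $\Omega_{\kappa(z)/K}$ spanned by the $\mathrm da$ with $a\in\kappa(g(z))$. We say that $g$ has \emph{rank at most $\rho$} if its rank is at most $\rho$ at every point of $X$, closed or not.
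\end{dfn}

\begin{xmps}[Example.]
Let $X^{(p)}$ be the pullback of $X$ along the Frobenius of $K$. The relative Frobenius $F:X\to X^{(p)}$ has rank $0$, because the image of $\kappa(F(z))$ in $\kappa(z)$ is the compositum $K\cdot\kappa(z)^p$.
\end{xmps}

\begin{lem} \label{rank}
Let $h:X'\to X$ and $g:X\to W$ be morphisms of projective $K$-schemes.
\begin{enumerate}
\item If $g$ has rank at most $\rho$, so does $g\circ h$.
\item If $h$ is finite flat of degree $p$ and $g\circ h$ has rank at most $\rho$, then $g$ has rank at most $\rho+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z'\in X'$ and $z=h(z')$. Let $V\subset\Omega_{\kappa(z)/K}$ be the subspace that defines the rank of $g$ at $z$. The corresponding subspace for $g\circ h$ at $z'$ is the image of $\kappa(z')\otimes V$ under
\begin{equation} \label{omega}
\kappa(z')\otimes_{\kappa(z)}\Omega_{\kappa(z)/K}\longrightarrow\Omega_{\kappa(z')/K}.
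\end{equation}
This proves the first assertion.

In the second one, every $z$ has a preimage $z'$, and $[\kappa(z'):\kappa(z)]\leq p$. Such an extension is separable or of prime degree, hence of the form $\kappa(z)[T]/(P)$. Then $\Omega_{\kappa(z')/K}$ is the quotient of
\[
\big(\kappa(z')\otimes\Omega_{\kappa(z)/K}\big)\oplus\kappa(z')\,\mathrm dT
\]
by the single relation $\mathrm dP$. So the kernel of \eqref{omega} has dimension at most one.
\end{proof}

\begin{lem} \label{quotient}
Let $Z$ be a variety and $g:Z\to W$ a morphism of projective $K$-schemes of rank at most $\rho$, with $\rho<\dim Z$. Then there are varieties $Z'$ and $Z_1$ and morphisms
\[
Z\overset b\longleftarrow Z'\overset h\longrightarrow Z_1\overset{g_1}\longrightarrow W
\]
such that $b$ is birational, $h$ is finite flat of degree $p$, and $g_1$ has rank at most $\rho+1$.
\end{lem}

\begin{proof}
Let $L$ be the function field of $Z$, let $w\in W$ be the image of its generic point, and set $L_0:=\kappa(w)\cdot L^p$. The space $\Omega_{L/L_0}$ is the quotient of $\Omega_{L/K}$ by the span of the $\mathrm da$ with $a\in\kappa(w)$. It is nonzero because $\dim_L\Omega_{L/K}\geq\dim Z>\rho$. So the finite purely inseparable extension $L/L_0$ is nontrivial, and there is a field $L_1$ with $L_0\subset L_1\subset L$ and $[L:L_1]=p$.

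The map $\Spec L\to Z\otimes_KL_1$ is the inclusion of a closed point of degree $p$. It defines an $L_1$-point of the Hilbert scheme $\mathrm{Hilb}^p(Z)$, which is projective over $K$. The inclusion $\kappa(w)\subset L_1$ defines an $L_1$-point of $W$. Choose also a variety $V$ over $K$ with function field $L_1$. We let $Z_1$ be the reduced closure of the image of
\[
\Spec L_1\longrightarrow V\times W\times\mathrm{Hilb}^p(Z).
\]
It is a variety with function field $L_1$, and we take for $g_1$ its projection to $W$.

Let $Z'\subset Z\times Z_1$ be the pullback of the universal family, with projections $b$ and $h$. The map $h$ is finite flat of degree $p$ with generic fiber $\Spec L$. Hence $Z'$ is integral with function field $L$, and $b$ is birational. The morphisms $g\circ b$ and $g_1\circ h$ agree at the generic point, so they are equal. The bound on the rank of $g_1$ now follows from the two assertions of lemma \ref{rank}.
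\end{proof}

\begin{prop} \label{key}
Let $g:X\to W$ be a morphism of projective $K$-schemes of rank at most $\rho$. If $X$ is $j$-essential, then $W$ is $j'$-essential for some
\[
j'\leq\frac{j+\rho}{p^s}.
\]
\end{prop}

\begin{proof}
We argue by induction on $j$, for all $g$ and $\rho\geq0$ at once.

If $je\leq\rho$, then $jp^s=j+je\leq j+\rho$, and we may take $j'=j$ by remark \ref{basic}.1. This includes the case $j=0$. If $X$ is $(j-1)$-essential, the induction hypothesis applies directly.

Assume now that $je>\rho$ and that $X$ is not $(j-1)$-essential. By lemma \ref{devissage}, $X$ contains a $j$-essential variety $Z$ of dimension $je$. This variety is not $(j-1)$-essential, and the restriction of $g$ to $Z$ has rank at most $\rho$. We apply lemma \ref{quotient} to this restriction. By lemma \ref{degree}, $Z'$ is $j$-essential and $Z_1$ is therefore $(j-1)$-essential. Since $g_1$ has rank at most $\rho+1$ and $(j-1)+(\rho+1)=j+\rho$, the induction hypothesis for $g_1$ gives the result.
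\end{proof}

The case of the relative Frobenius reads as follows.

\begin{cor} \label{contract}
If $X$ is $j$-essential, then $X^{(p)}$ is $j'$-essential for some $j'\leq j/p^s$. \qed
\end{cor}

\begin{thm} \label{insep}
Let $K$ be a field of characteristic $p$, $s$ a positive integer and $Q$ a power of $p$. Let $f_1,\ldots,f_m$ be forms over $K$ in $N$ variables, and let $\delta_i$ be the $p$-part of the degree of $f_i$. If
\[
N>\sum_{i=1}^m\delta_i^s\qquad\text{and}\qquad Q^s>\sum_{i=1}^m\frac{\delta_i^s-1}{p^s-1},
\]
then the $f_i$ have a nontrivial common zero in a $p'$-extension of $K^{1/Q}$.
\end{thm}

\begin{proof}
By proposition \ref{forms}, the zero scheme $X\subset\mathbb P^{N-1}_K$ is $j$-essential for some $j<Q^s$. Iterating corollary \ref{contract}, we find that $X^{(Q)}$ is $j'$-essential with $j'\leq j/Q^s<1$. So $X^{(Q)}$ has a point in a $p'$-extension of $K$. Finally, the isomorphism $K^{1/Q}\to K$, $a\mapsto a^Q$, identifies $X\otimes_KK^{1/Q}$ with $X^{(Q)}$.
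\end{proof}

\begin{xmps}
\begin{enumerate}
\item For $m$ forms of degree $p$ in more than $mp^s$ variables, the condition on $Q$ is $Q^s>m$. So one layer of $p$th roots is enough when $m<p^s$.
\item For one form whose degree $d>1$ is a power of $p$, in more than $d$ variables, we can take $Q=d$. This cannot be improved by adding variables. Indeed, let $K=\mathbb F_p(t_1,\ldots,t_N)$. Over $K^{p/d}$, the form $\sum t_kx_k^d$ is a power of $\sum t_k^{p/d}x_k^p$, which has no nontrivial zero in any separable extension.
\end{enumerate}
\end{xmps}

\section{Descent to the ground field} \label{descent}

We now remove the purely inseparable extension, assuming that the degree of imperfection is finite. The count of coefficients below is the one of Tsen and Lang (\cite{Lan52}). It was combined with extensions of odd degree by Leep in \cite{Lee13}.

\begin{thm} \label{main}
Let $K$ be a field of characteristic $p$ with $[K:K^p]\leq p^r$. Let $f_1,\ldots,f_m$ be forms over $K$ of degrees $d_1,\ldots,d_m$ in $N$ variables, and let $\delta_i$ be the $p$-part of $d_i$. If
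\[
N>\sum_{i=1}^md_i^r\,\delta_i^{r+1},
\]
and in particular if $N>\sum d_i^{2r+1}$, then the $f_i$ have a nontrivial common zero in a $p'$-extension of $K$.
\end{thm}

\begin{proof}
We set $s:=r+1$. Since the inequality in the statement is strict, there is a positive integer $c$ such that
\[
Nc^r>\sum_{i=1}^m(d_ic+1)^r\delta_i^s.
\]
We then choose a power $Q$ of $p$ with $Q\geq Nc^r$.

There are $\tau_1,\ldots,\tau_r\in K$ such that $K=K^p(\tau_1,\ldots,\tau_r)$, and hence $K=K^Q(\tau_1,\ldots,\tau_r)$. So $K$ is spanned over $K^Q$ by the monomials in the $\tau_k$ with exponents less than $Q$. We can therefore write
\[
f_i(x)=\widetilde f_i(\tau,x)\qquad\text{with}\qquad\widetilde f_i\in K^Q[T_1,\ldots,T_r][x_1,\ldots,x_N],
\]
where $\widetilde f_i$ is homogeneous of degree $d_i$ in $x$ and has degree less than $Q$ in each $T_k$.

Let $x(T)$ be a vector of $N$ polynomials with unknown coefficients, of degree at most $cQ$ in each $T_k$. There are $N':=N(cQ+1)^r$ unknowns. The polynomial $\widetilde f_i(T,x(T))$ has degree less than $(d_ic+1)Q$ in each $T_k$. Its vanishing is thus expressed by $(d_ic+1)^rQ^r$ forms of degree $d_i$ in the unknowns, with coefficients in $K^Q$. Over all these forms, the sum of the $s$th powers of the $p$-parts of the degrees is
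\[
\Sigma:=Q^r\sum_{i=1}^m(d_ic+1)^r\delta_i^s<Nc^rQ^r.
\]
It follows that $\Sigma<N'$ and $\Sigma<Q^{r+1}=Q^s$. So theorem \ref{insep} applies to this system over the field $K^Q$. As $(K^Q)^{1/Q}=K$, we obtain a $p'$-extension $L$ of $K$ and a nonzero vector $x(T)\in L[T_1,\ldots,T_r]^N$ such that
\[
\widetilde f_i(T,x(T))=0\qquad\text{for } i=1,\ldots,m.
\]

This vector may vanish at $T=\tau$. We expand it in the variables $U:=T-\tau$, and let $yU^\beta$, with $y\in L^N\setminus\{0\}$, be its lowest term for the lexicographic order. The coefficient of $U^{d_i\beta}$ in $\widetilde f_i(T,x(T))$ is $\widetilde f_i(\tau,y)=f_i(y)$. Hence $y$ is a common zero of the $f_i$.
\end{proof}

\begin{cor} \label{index}
Let $K$ and $f_1,\ldots,f_m$ satisfy the hypotheses of theorem \ref{main}, and let $X\subset\mathbb P^{N-1}_K$ be the zero scheme.
\begin{enumerate}
\item If the absolute Galois group of $K$ is a pro-$p$ group, then $X(K)\neq\emptyset$. In particular, such a field is $C_{2r+1}$.
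\item If all the $d_i$ are powers of $p$, then $X$ has a zero-cycle of degree one.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case, $K$ has no nontrivial $p'$-extension. In the second one, since $N>m$, the refined intersection of the $m$ equations with a linear subspace of dimension $m$ is a zero-cycle on $X$ of degree $\prod d_i$. This is a power of $p$, and the theorem provides a closed point of degree prime to $p$.
\end{proof}

\begin{xmps}
\begin{enumerate}
\item If $k$ is perfect of characteristic $p$, the fraction field of $k[[t_1,\ldots,t_r]]$ has degree of imperfection $r$. The theorem applies to it, although its transcendence degree over $k$ is infinite for $r>0$.
\item If $p=2$, then $m$ quadratic forms in more than $2^{2r+1}m$ variables have a nontrivial common zero in an extension of odd degree. In the terminology of \cite{Lee13}, $K$ has property $\mathcal A_{2r+1}(2)$.
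\item Let $K=\mathbb F_p((t_1))\cdots((t_r))$ and let $\nu$ be the norm form of $\mathbb F_{p^p}/\mathbb F_p$. The form
\[
\sum_{\alpha\in\{0,\ldots,p-1\}^r}t^\alpha\,\nu(x_\alpha)
\]
has degree $p$ and $p^{r+1}$ variables. In a $p'$-extension, the ramification index and the residue degree of the rank $r$ valuation of $K$ are prime to $p$. So $\nu$ remains anisotropic over the residue field, and the nonzero terms of the sum have distinct valuations. The form thus has no nontrivial zero there. This shows that $2r+1$ cannot be replaced by an exponent smaller than $r+1$.
\end{enumerate}
\end{xmps}

\begin{rmk}
For $s=1$, the Euler characteristic of coherent sheaves could be used in place of the genus. The proof of theorem \ref{main} needs $s>r$, which is why higher Morava theories appear as soon as $K$ is imperfect.
\end{rmk}

\section{Application to norm groups and zero-cycles} \label{appl}

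We finally return to the properties of Kato and Kuzumaki. As before, $K$ is a field of characteristic $p$. Recall that its finite extensions have the same degree of imperfection as $K$.

If $X$ is a projective scheme over a field $L$, we denote by $N_q(X)$ the subgroup of the Milnor $K$-group $K^M_q(L)$ generated by the norms from $K^M_q(\kappa(z))$, where $z$ runs through the closed points of $X$.

\begin{dfn} \label{KKdef}
The field $K$ is \emph{$C_i^q$ at $p$} if, for every finite extension $L/K$ and every hypersurface $X\subset\mathbb P^n_L$ of degree $d$ with $d^i\leq n$, the group $K^M_q(L)/N_q(X)$ is killed by an integer prime to $p$.
\end{dfn}

For $q=0$, this says that $X$ has a point in a $p'$-extension of $L$.

\begin{cor} \label{equiv}
The field $K$ is $C_i^0$ at $p$ for some $i$ if and only if its degree of imperfection $r$ is finite. The least such integer $i$ then satisfies $r\leq i\leq2r+1$.
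\end{cor}

\begin{proof}
The upper bound is theorem \ref{main}. Conversely, assume that $K$ contains $i+1$ elements $\tau_k$ that are $p$-independent. They remain so in every separable algebraic extension. Hence the form $\sum\tau^\alpha x_\alpha^p$, with $\alpha\in\{0,\ldots,p-1\}^{i+1}$, has no nontrivial zero in a $p'$-extension. As $p^i\leq p^{i+1}-1$, the field $K$ is not $C_i^0$ at $p$.
\end{proof}

\begin{thm} \label{KKq}
If $[K:K^p]=p^r$ and $0\leq q\leq r$, then $K$ is $C^q_{2(r-q)+1}$ at $p$.
\end{thm}

\begin{proof}
Let $X\subset\mathbb P^n_L$ be as in definition \ref{KKdef}, with $i=2(r-q)+1$. The group $G:=K^M_q(L)/N_q(X)$ is killed by the degree of any closed point of $X$. It is therefore enough to show that every symbol $\{b_1,\ldots,b_q\}$ vanishes in $G/pG$.

By the theorem of Bloch, Gabber and Kato (\cite{BK86}, theorem 2.1), the map $\mathrm{dlog}:K^M_q(L)/p\to\Omega^q_{L/\mathbb F_p}$ is injective. This settles the case where the $b_k$ are $p$-dependent.

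Otherwise, they are part of a $p$-basis of $L$. The union of the fields
\[
L_a:=L\big(b_1^{1/p^a},\ldots,b_q^{1/p^a}\big)
\]
is generated over its $p$th powers by the other $r-q$ elements of this basis. By theorem \ref{main}, $X$ has a point in a $p'$-extension of this union. The extension and the point are defined over some $L_a$, so $X$ has a point in an extension of $L_a$ of degree $\mu$ prime to $p$. Consequently, $N_q(X)$ contains $\mu$ times every norm from $L_a$.

We have $[L_a:L]=p^{aq}$. Adjoining the roots one at a time and using the projection formula, we get
\[
\mathrm N_{L_a/L}\big\{b_1^{1/p^a},\ldots,b_q^{1/p^a}\big\}=\{b_1,\ldots,b_q\}.
\]
So the class of our symbol in $G$ is killed by $\mu$, and it vanishes in $G/pG$.
\end{proof}

Since theorem \ref{main} applies to systems, it also produces lines on hypersurfaces. This controls the Chow group of zero-cycles at $p$.

\begin{prop}
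Assume that $[K:K^p]\leq p^r$. If $X\subset\mathbb P^n_K$ is a hypersurface of degree $d$, possibly singular, with $n\geq2d^{2r+2}$, then the degree induces an isomorphism
\[
\CH_0(X)\otimes\mathbb Z_{(p)}\simeq\mathbb Z_{(p)}.
\]
\end{prop}

\begin{proof}
By theorem \ref{main}, $X$ has a point in a $p'$-extension, so the map is surjective. Pullback to such an extension is injective on $\CH_0\otimes\mathbb Z_{(p)}$. To prove injectivity, we may thus assume that $X$ has a rational point $o$.

Let $f$ be an equation of $X$, and let $y$ be a closed point with residue field $L$. We view $o$ and $y$ as vectors in $L^{n+1}$. The conditions
\[
f(\lambda o+z)=0\qquad\text{and}\qquad f(\lambda y+z)=0\qquad\text{identically in }\lambda
\]
are given by $2d$ forms in $z$ of degree at most $d$. By theorem \ref{main}, they have a solution $z\neq0$ over a $p'$-extension $L'$ of $L$. Each of $o$ and $y$ is then either equal to $z$ in $X(L')$ or joined to it by a line contained in $X_{L'}$. So $o$ and $y$ are rationally equivalent on $X_{L'}$. Pushing forward to $X$, we obtain
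\[
[L':L]\,\big([y]-[L:K]\,[o]\big)=0.
\]
Hence $[o]$ generates $\CH_0(X)\otimes\mathbb Z_{(p)}$.
\end{proof}

\addcontentsline{toc}{section}{References}

\begin{thebibliography}{Hau12}

\bibitem[AE25]{AE25} T. Annala and E. Elmanto. \emph{Motivic Steenrod operations at the characteristic via infinite ramification}. Preprint, 2025.

\bibitem[BK86]{BK86} S. Bloch and K. Kato. \emph{$p$-adic \'etale cohomology}. Publ. Math. IH\'ES 63 (1986).

\bibitem[Blo94]{Blo94} S. Bloch. \emph{The moving lemma for higher Chow groups}. J. Algebraic Geom. 3 (1994).

\bibitem[Bra45]{Bra45} R. Brauer. \emph{A note on systems of homogeneous algebraic equations}. Bull. Amer. Math. Soc. 51 (1945).

\bibitem[CD19]{CD19} D.-C. Cisinski and F. D\'eglise. \emph{Triangulated categories of mixed motives}. Springer, 2019.

\bibitem[CM04]{CM04} J.-L. Colliot-Th\'el\`ene and D. Madore. \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}. J. Inst. Math. Jussieu 3 (2004).

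\bibitem[D\'eg18]{Deg18} F. D\'eglise. \emph{Bivariant theories in motivic stable homotopy}. Doc. Math. 23 (2018).

\bibitem[FS17]{FS17} M. Frankland and M. Spitzweck. \emph{Towards the dual motivic Steenrod algebra in positive characteristic}. arXiv:1711.05230.

\bibitem[GK26]{GK26} F. Gambardella and K. Kartas. \emph{Transfer principles and the Kato--Kuzumaki conjecture}. Preprint, 2026.

\bibitem[Hau12]{Hau12} O. Haution. \emph{Integrality of the Chern character in small codimension}. Adv. Math. 231 (2012). arXiv:1103.4084.

\bibitem[Hoy15]{Hoy15} M. Hoyois. \emph{From algebraic cobordism to motivic cohomology}. J. Reine Angew. Math. 702 (2015).

\bibitem[Izq18]{Izq18} D. Izquierdo. \emph{On a conjecture of Kato and Kuzumaki concerning Fano hypersurfaces}. Algebra Number Theory 12 (2018).

\bibitem[KK86]{KK86} K. Kato and T. Kuzumaki. \emph{The dimension of fields and algebraic $K$-theory}. J. Number Theory 24 (1986).

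\bibitem[Lan52]{Lan52} S. Lang. \emph{On quasi algebraic closure}. Ann. of Math. 55 (1952).

\bibitem[Lee13]{Lee13} D. Leep. \emph{The $u$-invariant of $p$-adic function fields}. J. Reine Angew. Math. 679 (2013).

\bibitem[Lev08]{Lev08} M. Levine. \emph{Oriented cohomology, Borel--Moore homology and algebraic cobordism}. Michigan Math. J. 57 (2008). arXiv:0807.2257.

\bibitem[LM07]{LM07} M. Levine and F. Morel. \emph{Algebraic cobordism}. Springer, 2007.

\bibitem[Mer91]{Mer91} A. Merkurjev. \emph{Simple algebras and quadratic forms}. Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem[Pri20]{Pri20} E. Primozic. \emph{Motivic Steenrod operations in characteristic $p$}. Forum Math. Sigma 8 (2020).

\bibitem[Ros08]{Ros08} M. Rost. \emph{On Frobenius, $K$-theory, and characteristic numbers}. Preprint, 2008.

\bibitem[Spi18]{Spi18} M. Spitzweck. \emph{A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains}. M\'em. Soc. Math. Fr. 157 (2018).

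\bibitem[Voe02]{Voe02} V. Voevodsky. \emph{Motivic cohomology groups are isomorphic to higher Chow groups in any characteristic}. Int. Math. Res. Not. (2002).

\bibitem[Wit15]{Wit15} O. Wittenberg. \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}. Duke Math. J. 164 (2015).

\end{thebibliography}

\end{document}
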